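\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}

\newcommand{\BB}{{\mathbb B}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Interpolation sets for $A^\infty$]
{On the Alexander--Taylor--Williams theorem in several complex variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be a smoothly bounded pseudoconvex domain of finite type in $\CC^n$,
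for example the unit ball. We characterize the closed sets $E\subset\partial\Omega$
on which every smooth function agrees with a holomorphic function smooth up to
the boundary. They are the totally real sets for which $\log\dist(\cdot,E)$
satisfies a mean-value estimate along analytic disks. This extends to all dimensions
a theorem proved for the unit disk by Alexander, Taylor and Williams in 1971.
As applications, we determine the real-analytic interpolation manifolds in
real-analytic pseudoconvex boundaries, and we exhibit a Jordan curve in the sphere
that is an interpolation set for smooth functions but not for the ball algebra.
\end{abstract}


\maketitle

\section{Introduction}\label{S:intro}

Let $\Omega$ be a bounded domain in $\CC^n$ with $C^\infty$ boundary.
The algebra $A^\infty(\Omega)$ consists of the holomorphic functions on $\Omega$
all of whose derivatives extend continuously to $\overline\Omega$.
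A closed set $E\subset\partial\Omega$ is an {\em interpolation set} if,
for each $f\in C^\infty(\CC^n)$, there exists $g\in A^\infty(\Omega)$ with $g=f$ on $E$.

One can also prescribe derivatives. A smooth function is {\em flat} on $E$
if it vanishes there to infinite order. We call $E$ an
{\em interpolation set of infinite order} if, for each $f\in C^\infty(\CC^n)$
with $\dbar f$ flat on $E$, there exists $g\in A^\infty(\Omega)$ with $g-f$ flat on $E$.

For the unit disk $\DD$, the interpolation sets were determined by
Alexander, Taylor and Williams \cite{ATW}. They are the closed subsets $E$
of the circle $\TT$ such that
\begin{equation}\label{E:ATW}
\frac1{|I|}\int_I\log\frac1{\dist(\zeta,E)}\,|d\zeta|\le C\log\frac1{|I|}+C'
\qquad(I\text{ an arc of }\TT).
\end{equation}
The corresponding problem in several variables has been studied since the 1970s.
There are sufficient conditions, and there are results for subsets of special
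submanifolds \cite{HS,CC1,CC2,BO,No1,No2}, but to our knowledge no characterization
has been found, even for the ball. The introduction of \cite{Gu} gives an
account of the problem, and we return to the earlier work in \S\ref{S:history}.

An {\em analytic disk} in $\Omega$ is a holomorphic map $\phi$ of a neighborhood of
$\overline\DD$ into $\Omega$. A smooth submanifold of $\CC^n$ is {\em totally real}
if none of its tangent spaces contains a complex line. We call a closed set
{\em totally real} if, near each of its points, it is contained in such a submanifold.
Finite type is understood in the sense of D'Angelo \cite{DA}; all strictly
pseudoconvex domains have it. We shall prove the following characterization.

\begin{thm}\label{T:main}
Let $\Omega$ be a smoothly bounded pseudoconvex domain of finite type.
A nonempty closed set $E\subset\partial\Omega$ is an interpolation set if and only if
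it is totally real and there is a constant $C$ such that
\begin{equation}\label{E:disk}
\frac1{2\pi}\int_\TT\log\frac1{\dist(\phi(\zeta),E)}\,|d\zeta|
\le C\log^+\frac1{\dist(\phi(0),\partial\Omega)}+C
\end{equation}
for every analytic disk $\phi$ in $\Omega$.
\end{thm}

Taken by itself, condition \eqref{E:disk} governs the interpolation of derivatives.

\begin{thm}\label{T:jets}
Let $\Omega$ be as in Theorem~\ref{T:main}, and let $E\subset\partial\Omega$ be
nonempty and closed. The following are equivalent:
\begin{itemize}
\item[(i)] $E$ satisfies \eqref{E:disk};
\item[(ii)] every closed subset of $E$ is an interpolation set of infinite order;
\item[(iii)] every closed subset of $E$ with at most one accumulation point
is an interpolation set of infinite order.
\end{itemize}
\end{thm}

\begin{rems}
(i) If $\Omega=\DD$, then the supremum of the left-hand side of \eqref{E:disk}
over all disks with $\phi(0)=z$ is the Poisson integral of $\log(1/\dist(\cdot,E))$ at $z$.
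A dyadic decomposition of the Poisson kernel then shows that \eqref{E:disk} is
equivalent to \eqref{E:ATW}.

(ii) The reference to subsets in Theorem~\ref{T:jets} cannot be dropped.
If $\Omega$ is the ball and $n\ge2$, then the whole sphere violates \eqref{E:disk},
yet it is an interpolation set of infinite order by the Hartogs--Bochner theorem.

(iii) Condition \eqref{E:disk} passes to closed subsets. It also passes to
finite unions, because $\dist(\cdot,E\cup F)$ is the minimum of
$\dist(\cdot,E)$ and $\dist(\cdot,F)$. This has the following consequences.
\end{rems}

\begin{cor}\label{C:local}
Let $\Omega$ be as in Theorem~\ref{T:main}.
\begin{itemize}
\item[(i)] Every interpolation set is an interpolation set of infinite order.
\item[(ii)] A finite union of interpolation sets is an interpolation set
if and only if it is totally real.
\item[(iii)] A closed set $E\subset\partial\Omega$ is an interpolation set provided that
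each of its points has a closed neighborhood in $E$ that is one.
\end{itemize}
\end{cor}

\begin{proof}
For (i), combine the two theorems. Parts (ii) and (iii) follow from
Theorem~\ref{T:main}, the last remark and compactness.
\end{proof}

We give two applications. In the first, the criterion reduces to a condition
on tangent spaces. A submanifold $M$ of $\partial\Omega$ is {\em complex-tangential}
if $iT_pM\subset T_p\partial\Omega$ for all $p\in M$.

\begin{thm}\label{T:analytic}
Let $\Omega$ be a bounded pseudoconvex domain with real-analytic boundary,
and let $M$ be a real-analytic submanifold of $\partial\Omega$.
Then all compact subsets of $M$ are interpolation sets if and only if
$M$ is totally real and complex-tangential.
\end{thm}

The second application is a phenomenon that cannot occur in one variable.
Let $\BB$ be the unit ball of $\CC^2$, and let $A(\BB)$ be the algebra of
continuous functions on $\overline\BB$ that are holomorphic on $\BB$.

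\begin{thm}\label{T:curve}
There is a H\"older-continuous Jordan curve $E\subset\partial\BB$ that is an
interpolation set for $A^\infty(\BB)$, but is not the zero set in $\overline\BB$
of any function in $A(\BB)$. Moreover $A(\BB)|_E\ne C(E)$.
\end{thm}

The paper is arranged as follows. The results that we quote are listed in
\S\ref{S:background}. In \S\ref{S:extension} we use a gluing argument to turn
\eqref{E:disk} into a plurisubharmonic function comparable to $\log\dist(\cdot,E)$
on a pseudoconvex neighborhood of $\overline\Omega\setminus E$.
In \S\ref{S:amplify} we glue again, this time across a sequence of scales,
to make the singularity of that function slightly stronger than logarithmic.
Theorems~\ref{T:main} and \ref{T:jets} are deduced in \S\ref{S:proof},
and the two applications occupy \S\ref{S:analytic} and \S\ref{S:curve}.
We close in \S\ref{S:history} with a comparison with the literature.

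\section{Background on pseudoconvex domains}\label{S:background}

Let $\Omega$ be as in Theorem~\ref{T:main}, and let $E$ be a nonempty closed subset
of $\partial\Omega$. We write
$$
\delta(z):=\dist(z,\partial\Omega),\qquad d(z):=\dist(z,E),\qquad L(z):=\log(1/d(z)).
$$
Our statements are unaffected by dilations. Until the end of \S\ref{S:analytic}
we therefore assume that $\overline\Omega$ lies in an open ball $V$ of diameter $1/e$,
so that $L>1$ on $V$. Sets such as $\{d<t\}$ are understood to be subsets of $V$.
The letters $c,C$ denote positive constants that may change from line to line,
and `psh' stands for plurisubharmonic.

The complex Hessian of a real function $u$ is
$\cH u(\xi):=\sum_{j,k}u_{z_j\overline z_k}\xi_j\overline\xi_k$.
We write $\cH u\ge a$ if $\cH u(\xi)\ge a|\xi|^2$ for all $\xi\in\CC^n$.
Fix a smooth defining function $\rho$ on $\CC^n$, negative in $\Omega$
and positive off $\overline\Omega$. On $V$ we have $|\rho|\asymp\delta\le d$ and
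\begin{equation}\label{E:Levi}
\cH\rho(\xi)\ge-C|\rho||\xi|^2-C|\partial\rho(\xi)||\xi|.
\end{equation}
On $\partial\Omega$, this follows from pseudoconvexity on splitting $\xi$ into
its complex-tangential and normal parts. At other points it follows by comparison
with a nearest boundary point.

We also fix a regularized distance $r$ to $E$ \cite[Chapter~VI]{St}.
This is a smooth function off $E$ with $c_0d\le r\le d$, whose derivatives of
order $j$ are $O(d^{1-j})$. For $R>0$, we let $\chi_R$ be a smooth function with
values in $[0,1]$, equal to $1$ on $\{d\le R/2\}$ and supported where $d<R$,
whose derivatives of order $j$ are $O(R^{-j})$.

\begin{thm}\label{T:Poletsky}
If $h$ is a continuous real function on $\Omega$, then
$$
u(z):=\inf\Bigl\{\frac1{2\pi}\int_\TT h(\phi(\zeta))\,|d\zeta|:
\phi\text{ an analytic disk in }\Omega,\ \phi(0)=z\Bigr\}
$$
is psh or identically $-\infty$, and $u\le h$.
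\end{thm}

\begin{proof}
This is Poletsky's theorem \cite{Po}.
\end{proof}

In the proofs of Theorems~\ref{T:main} and \ref{T:jets},
finite type enters only through the next result.

\begin{thm}\label{T:Catlin}
Each point of $\partial\Omega$ has a neighborhood $U$ for which there are
$c,\epsilon>0$ with the following property. For every small $t>0$, there is a
smooth function $\lambda$ on $U\cap\{-t<\rho<0\}$ with $|\lambda|\le1$ and
$\cH\lambda\ge ct^{-\epsilon}$.
\end{thm}

\begin{proof}
See Catlin \cite[Theorem~9.2]{Cat}. If $\Omega$ is strictly pseudoconvex, or if $n=1$,
one can simply choose $\rho$ strictly psh near $\partial\Omega$ and
take $\lambda=e^{\rho/t}$.
\end{proof}

\begin{thm}\label{T:Hormander}
Let $\psi$ be a psh function on a bounded pseudoconvex open set $\Omega'$,
and let $\alpha$ be a $\dbar$-closed $(0,1)$-form with
$\int_{\Omega'}|\alpha|^2e^{-\psi}<\infty$. Then $\alpha=\dbar v$ for some
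$v$ with $\int_{\Omega'}|v|^2e^{-\psi}<\infty$.
\end{thm}

\begin{proof}
See H\"ormander \cite[Theorem~4.4.2]{Ho}.
\end{proof}

\begin{lem}\label{L:almost}
If $E$ is totally real, then each $f\in C^\infty(\CC^n)$ agrees on $E$
with some $f_1\in C^\infty(\CC^n)$ such that $\dbar f_1$ is flat on $E$.
\end{lem}

\begin{proof}
This is the standard almost-analytic extension (cf.\ \cite{HW}).
By Borel's construction, a compactly supported smooth function on $\RR^n$
has a smooth extension to $\CC^n$, supported arbitrarily near the original support,
whose $\dbar$ is flat on $\RR^n$. Locally $E$ lies in a totally real manifold of
dimension $n$. Extending a parametrization of this manifold in the same way,
we get a local diffeomorphism of $\CC^n$ whose $\dbar$ is flat on $\RR^n$.
This proves the lemma for $f$ with small support, and the general case
follows by a partition of unity.
\end{proof}

\section{Gluing across the boundary}\label{S:extension}

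By a {\em barrier} for $E$ we mean a psh function $u_0$, defined on
$\Omega\cap\{d<d_0\}$ for some $d_0>0$, such that, for some constant $A_0>0$,
\begin{equation}\label{E:barrier}
A_0\log\delta-A_0\le u_0\le\log d+A_0.
\end{equation}
If $E$ satisfies \eqref{E:disk}, then Theorem~\ref{T:Poletsky} with $h=\log d$
provides a barrier. The lower bound in \eqref{E:barrier} degenerates along the whole
of $\partial\Omega$. We shall show that it can be made to degenerate only at $E$,
and that the function can then be continued across $\partial\Omega\setminus E$.

\begin{thm}\label{T:extension}
There is an integer $m\ge1$, depending only on $\Omega$, with the following property.
If $E$ has a barrier, then there exist a pseudoconvex open set $\Omega'$,
a psh function $u$ on $\Omega'$, and constants $c,A>0$, such that
\begin{equation}\label{E:extension}
\{\rho<cd^{m+1}\}\subset\Omega'\subset\{\rho<d^{m+1}\}
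\qquad\text{and}\qquad -AL\le u\le-L.
\end{equation}
In particular, $E$ has a barrier if and only if it satisfies \eqref{E:disk}.
\end{thm}

The point is that a thin shell about $\partial\Omega$ carries bounded functions
with very large Hessian, and these absorb the errors caused by $r$ and by cutoffs.
We shall use the following inequality, valid for smooth real $\chi$ and $\lambda$:
\begin{equation}\label{E:patch}
\cH(\chi^2e^\lambda)(\xi)\ge
e^\lambda\bigl(\chi^2\cH\lambda(\xi)-2|\partial\chi(\xi)|^2+2\chi\cH\chi(\xi)\bigr).
\end{equation}
Indeed, the two sides differ by
$e^\lambda|\chi\partial\lambda(\xi)+2\partial\chi(\xi)|^2$.

\begin{lem}\label{L:twosided}
There exists $\epsilon>0$ such that, for every small $t>0$, there is a smooth function
$\lambda_t$ on $\{|\rho|<t\}$ with $0\le\lambda_t\le1$ and $\cH\lambda_t\ge t^{-\epsilon}$.
\end{lem}

\begin{proof}
Cover $\partial\Omega$ by finitely many balls $U_j$, so small that
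Theorem~\ref{T:Catlin} applies on the doubled ball, and that the derivative of $\rho$
in some fixed direction $\nu_j$ has a positive lower bound there.
For suitable $C,C'$ and all small $t$, the translation $z\mapsto z-Ct\nu_j$
maps $U_j\cap\{|\rho|<t\}$ into $\{-C't<\rho<0\}$. We thus obtain functions $\mu_j$
on $U_j\cap\{|\rho|<t\}$ with $|\mu_j|\le1$ and $\cH\mu_j\ge ct^{-\epsilon_0}$,
for some $\epsilon_0>0$. Choose real $\sigma_j\in C_c^\infty(U_j)$ with
$\sum_j\sigma_j^2=1$ near $\partial\Omega$, and put
$\lambda_t:=\sum_j\sigma_j^2e^{\mu_j-1}$. By \eqref{E:patch},
$\cH\lambda_t\ge ct^{-\epsilon_0}-C$, so any $\epsilon\in(0,\epsilon_0)$ will do.
\end{proof}

From now on, $m$ is a fixed integer with $m\epsilon\ge3$, and $\theta:=1/(m+1)$.

\begin{lem}\label{L:shell}
Let $K>0$. If $c_1>0$ is small enough, then there is a smooth function $\tau$ on
$S:=\{|\rho|<c_1d^m\}$ with $0\le\tau\le1$ and $\cH\tau\ge Kd^{-2}$.
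\end{lem}

\begin{proof}
For $k\ge1$, let $\sigma_k:=\chi_{2^{1-k}}-\chi_{2^{-1-k}}$ and $t_k:=c_12^{(1-k)m}$.
Then $\sigma_k=1$ on $\{2^{-k-1}\le d\le2^{-k}\}$, and its support lies in
$\{2^{-k-2}\le d<2^{1-k}\}$. On the part of this support in $S$ we have $|\rho|<t_k$.
Hence
$$
\tau:=\frac19\sum_{k\ge1}\sigma_k^2\exp(\lambda_{t_k})
$$
is smooth on $S$. Each point lies in at most three of the supports, so $0\le\tau\le1$.
Where $2^{-k-1}\le d\le2^{-k}$, inequality \eqref{E:patch} gives
$$
9\cH\tau\ge t_k^{-\epsilon}-Cd^{-2}\ge\bigl((4^mc_1)^{-\epsilon}-C\bigr)d^{-2},
$$
with $C$ independent of $c_1$.
\end{proof}

\begin{lem}\label{L:bump}
For every sufficiently large $\ell$, there is a continuous psh function $b_\ell$
on $G:=\{\rho<d^{m+1}\}$ such that
$$
0\le b_\ell\le1,\qquad b_\ell=0\ \text{ where }L\le\theta\ell,\qquad
b_\ell\ge1/4\ \text{ where }L\ge\ell.
$$
\end{lem}

\begin{proof}
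Put $R:=e^{-\theta\ell}$ and $t:=R^m$. On $G':=G\cap\{d<2R,\ \rho>-t\}$
we have $\rho<(2R)^{m+1}\le t/20$, and we may define
$$
h:=\chi_R+\tfrac14\lambda_t+4(e^{\rho/t}-1)-\tfrac12.
$$
By \eqref{E:Levi}, $\cH(e^{\rho/t})\ge-C$ where $|\rho|<t$.
So $\cH h\ge\frac14R^{-3}-CR^{-2}\ge0$ for large $\ell$.
The term $4(e^{\rho/t}-1)$ has modulus less than $1/4$ if $|\rho|\le t/20$,
and it is less than $-1$ if $\rho\le-t/2$.
Consequently $h\le1$ on $G'$, and $h<0$ wherever $d\ge R$ or $\rho\le-t/2$.
Let $b_\ell$ be $\max\{h,0\}$ on $G'$ and $0$ on the rest of $G$.
It is psh, and vanishes where $d\ge R$. Finally, if $L\ge\ell$, then
$d\le R^{m+1}\le R/2$ and $|\rho|\le CR^{m+1}\le t/20$, so $h\ge1/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:extension}]
Let $\eta$ be any positive constant multiple of $r^{m+1}$. On
$\{\rho<\eta/2\}\setminus E$, consider
$$
q:=-\log(1-\rho/\eta)=\log\eta-\log g,\qquad\text{where }g:=\eta-\rho.
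$$
Here $g\ge\eta/2$ and $g\ge|\rho|$, and the derivatives of $\eta$ of order $j$
are $O(\eta d^{-j})$. From \eqref{E:Levi} we get, for $|\xi|=1$,
$$
\cH(-\log g)(\xi)=\frac{\cH\rho(\xi)-\cH\eta(\xi)}g+\frac{|\partial g(\xi)|^2}{g^2}
\ge-\frac C{d^2}-C\frac{|\partial g(\xi)|}g+\frac{|\partial g(\xi)|^2}{g^2}.
$$
Thus there is a constant $C_1$, {\em independent of the multiple chosen}, such that
\begin{equation}\label{E:q}
\cH q\ge-C_1d^{-2}\qquad\text{and}\qquad\cH\log r\ge-C_1d^{-2}.
\end{equation}
Apply Lemma~\ref{L:shell} with $K=4C_1$, taking $c_1\le1$ so small that the closure
of $S$ lies in $V$. We set $\eta:=\gamma c_1r^{m+1}$, where $\gamma\in(0,1/2]$
will be chosen below. Note that $\eta\le c_1d^m/4$.

We first construct $\Omega'$. The function $p:=q+\tau/4$ is psh on
$S\cap\{\rho<\eta/2\}$, and $p<1/4$ on $S\cap\Omega$. Put
$$
\Omega':=\Omega\cup\{z\in S:\rho(z)<\eta(z)/2,\ p(z)<1/2\}.
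$$
Since $\log(5/4)<1/4$ and $\log(5/3)>1/2$, we have
$\{\rho<\eta/5\}\subset\Omega'\subset\{\rho<2\eta/5\}$.
This gives the inclusions in \eqref{E:extension}. It also shows that $p\to1/2$
at each point of $\partial\Omega'\setminus E$. So the function equal to
$\max\{5,(1/2-p)^{-1}\}$ on $\Omega'\cap S$, and to $5$ on $\Omega$, is psh on $\Omega'$
and tends to infinity at these points. The sum of the $b_\ell$ over all large integers
$\ell$ is locally finite on $\Omega'$, and it tends to infinity as $d\to0$.
Adding the two functions, we obtain a psh exhaustion of $\Omega'$,
which is therefore pseudoconvex.

Next we continue the barrier $u_0$. Subtracting a constant, we may suppose that
$u_0\le\log d$. With $\kappa:=mA_0$, the lower bound in \eqref{E:barrier} gives
\begin{equation}\label{E:deep}
u_0\ge\kappa\log d-C_2\qquad\text{where }\rho<-c_1d^m/2,
\end{equation}
and $C_2$ does not depend on $\gamma$. On $\Omega'\cap S$ define
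$$
\beta:=\log r+\kappa q+(1+\kappa)\tau+C_3,\qquad C_3:=\kappa\log2-\log c_0.
$$
This function is psh by \eqref{E:q}. Where $\rho>-\eta$, we have $q>-\log2$,
and so $\beta\ge\log d$. On the band $\{-c_1d^m<\rho<-c_1d^m/2\}$, we have
$1-\rho/\eta\ge1/(2\gamma d)$, and so
$$
\beta\le\kappa\log d+\kappa\log(2\gamma)+1+\kappa+C_3.
$$
We fix $\gamma$ so small that the right-hand side is at most $\kappa\log d-C_2$.
Then the three prescriptions
$$
u_1:=
\begin{cases}
u_0, &\rho<-c_1d^m/2,\\
\max\{u_0,\beta\}, &-c_1d^m<\rho<0,\\
\beta, &\rho>-\eta,
\end{cases}
$$
agree where they overlap, and they define a psh function on $\Omega'\cap\{d<d_0\}$.
On $\Omega'\cap S$ we have $\log d-C\le q\le1/2$, whence
$(1+\kappa)\log d-C\le\beta\le\log d+C$. In view of \eqref{E:deep}, and because $L>1$,
after subtracting a constant from $u_1$ we have $-A_1L\le u_1\le-L$ for some $A_1$.

To remove the restriction $d<d_0$, fix a large $\ell$ with $e^{-\theta\ell}<d_0$,
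and put $u_2:=u_1+8A_1\ell b_\ell$. Then $u_2\ge0$ where $\ell\le L\le2\ell$,
and $u_2<0$ where $L\le\theta\ell$. Hence the function equal to $u_2$ where $L>\ell$,
to $\max\{u_2,0\}$ where $\log(1/d_0)<L<2\ell$, and to $0$ where $L<\theta\ell$,
is psh on $\Omega'$. Subtracting a constant from it, we obtain $u$ as in
\eqref{E:extension}.

Lastly, the sub-mean-value inequality for $u\circ\phi$ shows that the mean of
$L\circ\phi$ on $\TT$ is at most $AL(\phi(0))$. Since $d\ge\delta$,
this implies \eqref{E:disk}. The converse was noted at the start of the section.
\end{proof}

\section{Amplifying the singularity}\label{S:amplify}

Used as weights in Theorem~\ref{T:Hormander}, multiples of $u$ force solutions to
vanish on $E$ to any prescribed finite order. For infinite order we need a weight
more singular than all of these, but one that is still admissible for a given flat datum.

\begin{thm}\label{T:amplify}
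Let $\Omega'$ and $u$ be as in Theorem~\ref{T:extension}, and let
$h:\Omega'\to[0,\infty)$ satisfy $h\le C_Nd^N$ for every $N$.
Then there is a locally bounded psh function $\psi$ on $\Omega'$ such that
$he^{-\psi}$ is bounded and $e^\psi\le C_N'd^N$ for every $N$.
\end{thm}

The proof multiplies $u$ repeatedly by a fixed factor $a>1$,
each time on a smaller neighborhood of $E$.

\begin{proof}
Let $a:=1+\theta/(32(A+1))$. For large $\ell$, the psh function
$w_\ell:=\theta\ell b_\ell/4$ vanishes where $L\le\theta\ell$, and satisfies
\begin{equation}\label{E:w}
0\le w_\ell\le L/4\ \text{ on }\Omega',\qquad
w_\ell\ge\theta L/32\ \text{ where }\ell\le L\le2\ell.
\end{equation}

Starting from $\psi_0:=u$, we construct negative psh functions $\psi_k$ on $\Omega'$
such that $\psi_k-a^ku$ is bounded. Given $\psi_k$, choose a large number $\ell_k$,
exceeding $\ell_{k-1}+1$ if $k\ge1$, such that
\begin{equation}\label{E:choice}
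|\psi_k-a^ku|\le a^kL/4\quad\text{and}\quad h\le\exp\bigl(-(A+1)a^{k+1}L\bigr)
\qquad\text{where }L\ge\theta\ell_k.
\end{equation}
Put $\psi_k':=\psi_k+a^kw_{\ell_k}$. By \eqref{E:w} and \eqref{E:choice},
\begin{equation}\label{E:psik}
-(A+1)a^kL\le\psi_k\le\psi_k'\le-a^kL/2\qquad\text{where }L\ge\theta\ell_k.
\end{equation}
In particular, where $\ell_k\le L\le2\ell_k$,
$$
a\psi_k'-\psi_k=(a-1)\psi_k+a^{k+1}w_{\ell_k}
\ge a^kL\bigl(\theta/32-(a-1)(A+1)\bigr)=0.
$$
We can therefore define a psh function on $\Omega'$ by
$$
\psi_{k+1}:=
\begin{cases}
\max\{\psi_k,a\psi_k'\}, &L<2\ell_k,\\
a\psi_k', &L>\ell_k.
\end{cases}
$$
Where $L\le\theta\ell_k$, we have $\psi_k'=\psi_k<0$, and so $\psi_{k+1}=\psi_k$.
Where $L\ge\theta\ell_k$, inequality \eqref{E:psik} gives
\begin{equation}\label{E:psik1}
-(A+1)a^{k+1}L\le\psi_{k+1}\le-a^kL/2.
\end{equation}
Thus $\psi_{k+1}$ is negative. Also $\psi_{k+1}-a^{k+1}u$ is bounded,
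so the induction continues.

The sequence $(\psi_k)$ is locally eventually constant, so its limit $\psi$ is psh.
Where $L\le\theta\ell_0$, it equals $u$ and is bounded. Where
$\theta\ell_k\le L\le\theta\ell_{k+1}$, it equals $\psi_{k+1}$, and there
\eqref{E:choice} and \eqref{E:psik1} give $he^{-\psi}\le1$ and $e^\psi\le d^{a^k/2}$.
As $a^k\to\infty$, the result follows.
\end{proof}

\section{Completion of the proofs of Theorems~\ref{T:main} and \ref{T:jets}}\label{S:proof}

The necessity of \eqref{E:disk} in both theorems comes from the following lemma.

\begin{lem}\label{L:necessity}
Suppose that $E$ does not satisfy \eqref{E:disk}. Then there exist a closed set
$F\subset E$ with at most one accumulation point, and a function $f\in C^\infty(\CC^n)$
with $\dbar f$ flat on $F$, such that no element of $A^\infty(\Omega)$ agrees with $f$ on $F$.
\end{lem}

\begin{proof}
Denote the left-hand side of \eqref{E:disk} by $I(\phi,E)$. With our normalization,
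it is positive, increasing and subadditive as a function of the set.
By compactness, there is a point $p\in E$ such that \eqref{E:disk} fails for
$E\cap\overline B(p,R)$, for every $R>0$.

We shall construct finite sets $F_j\subset E$, analytic disks $\phi_j$,
numbers $s_j\in(0,1/e)$ and unit vectors $e_j$. We write $z_j:=\phi_j(0)$ and
$\Lambda_j(w):=\langle w-z_j,e_j\rangle$. Suppose that the first $j-1$ steps are done.
Let $P_j:=\{p\}\cup F_1\cup\dots\cup F_{j-1}$ and $R_j:=\min\{1/j,s_1,\dots,s_{j-1}\}$.
There is a number $\kappa_j\in(0,n^{-1/2}]$ such that any $\#P_j$ nonzero vectors $v$
admit a common orthonormal basis in which all the coordinates of each $v$ have
modulus at least $\kappa_j|v|$. Indeed, for a random basis, the probability that a
given coordinate of a given vector fails this test is independent of the vector,
and tends to zero with $\kappa_j$.

By the choice of $p$, there is an analytic disk $\phi_j$ such that
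$$
I\bigl(\phi_j,E\cap\overline B(p,R_j)\bigr)>nj\log(1/s_j),
\qquad\text{where }s_j:=\kappa_j\delta(z_j)/2.
$$
Since $\phi_j(\TT)$ is compact in $\Omega$, the same inequality holds for some
finite subset $F'$ of $E\cap\overline B(p,R_j)$. Take a basis as above for the vectors
$w-z_j$ $(w\in P_j)$. As $e$ runs through this basis, the $n$ sets
$\{w\in F':|\langle w-z_j,e\rangle|\ge\kappa_j|w-z_j|\}$ cover $F'$.
So one of them, say $F_j$, corresponding to $e=e_j$, satisfies
\begin{equation}\label{E:large}
I(\phi_j,F_j)>j\log(1/s_j).
\end{equation}
This completes the $j$th step.

Let $F:=\{p\}\cup\bigcup_jF_j$. It is closed, and accumulates at most at $p$.
By construction $|\Lambda_j|\ge2s_j$ on $P_j\cup F_j$. The later sets $F_i$ lie
within $s_j$ of $p$, so $|\Lambda_j|\ge s_j$ on all of $F$.

Let $X$ be the Fr\'echet space of those $f\in C^\infty(\CC^n)$ with $\dbar f$ flat on $F$,
and suppose that every $f\in X$ agrees on $F$ with some $g\in A^\infty(\Omega)$.
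Apply the open mapping theorem to the projection $(f,g)\mapsto f$ from the space of
such pairs. We find $k$ and $C$ such that $g$ can always be chosen with
$\|g\|_{C^1(\overline\Omega)}\le C\|f\|_{C^k(\CC^n)}$.
Fix $\omega\in C^\infty(\CC)$ with $\omega(\zeta)=1/\zeta$ for $|\zeta|>1/2$.
The function $f_j:=s_j^{-1}\omega(\Lambda_j/s_j)$ equals $1/\Lambda_j$ near $F$,
so it lies in $X$, and its $C^k$-norm is at most $Cs_j^{-k-1}$.
Let $g_j$ be a corresponding interpolant, and put $h_j:=1-\Lambda_jg_j$.
Then $h_j(z_j)=1$ and $h_j=0$ on $F$, and hence $|h_j|\le Cs_j^{-k-1}\dist(\cdot,F)$
on $\Omega$. By Jensen's inequality and \eqref{E:large},
$$
0\le\frac1{2\pi}\int_\TT\log|h_j(\phi_j(\zeta))|\,|d\zeta|\le C+(k+1-j)\log(1/s_j).
$$
This is false for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:jets}]
Clearly (ii) implies (iii), and (iii) implies (i) by Lemma~\ref{L:necessity}.
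Suppose that (i) holds. As it passes to closed subsets, it is enough to show that
$E$ itself is an interpolation set of infinite order.

Let $f\in C^\infty(\CC^n)$, with $\dbar f$ flat on $E$. Take $\Omega'$ from
Theorem~\ref{T:extension}, and take $\psi$ from Theorem~\ref{T:amplify} with
$h=|\dbar f|^2$. By Theorem~\ref{T:Hormander}, there is a function $v$ on $\Omega'$
such that $g:=f-v$ is holomorphic and $\int_{\Omega'}|v|^2e^{-\psi}<\infty$.
Since $\Omega'\supset\overline\Omega\setminus E$, it remains only to prove that
every derivative of $v$ tends to zero as $d(z)\to0$ with $z\in\overline\Omega\setminus E$.

For such $z$, the first inclusion in \eqref{E:extension} shows that $\Omega'$ contains a
ball $B$ with center $z$ and radius $cd(z)^{m+1}$, on which $d\asymp d(z)$.
Fix an order $k$, and let $N>(m+1)(n+k)$. The upper bound for $e^\psi$ gives
$\|v\|_{L^2(B)}\le Cd(z)^N$. Let $T$ be the Taylor polynomial of $f$ of degree $N$
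at a point of $E$ nearest to $z$. It is holomorphic, because $\dbar f$ is flat at that
point. Moreover $|f-T|\le Cd(z)^N$ and $|\nabla^k(f-T)|\le Cd(z)^{N-k}$ on $B$.
Cauchy's estimates for the holomorphic function $g-T=(f-T)-v$ on $B$ now give
$$
|\nabla^kv(z)|\le|\nabla^k(f-T)(z)|+|\nabla^k(g-T)(z)|\le Cd(z)^{N-(m+1)(n+k)},
$$
and this tends to zero. Thus $g\in A^\infty(\Omega)$ and $g-f$ is flat on $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Sufficiency follows from Lemma~\ref{L:almost} and Theorem~\ref{T:jets}.
Conversely, let $E$ be an interpolation set. It satisfies \eqref{E:disk} by
Lemma~\ref{L:necessity}. Choose $g\in A^\infty(\Omega)^n$ with $g(z)=\overline z$ on $E$,
extend it smoothly to $\CC^n$, and put $\Phi(z):=\overline z-g(z)$.
At $p\in E$, the differential of $\Phi$ is $\xi\mapsto\overline\xi-g'(p)\xi$,
with $g'(p)$ complex-linear. Its kernel cannot contain both $\xi$ and $i\xi$
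unless $\xi=0$. Among the $2n$ real components of $\Phi$, select a maximal family
with independent differentials at $p$. Near $p$, their common zero set is a manifold
containing $E$, whose tangent space at $p$ is this kernel.
This manifold is therefore totally real near $p$.
\end{proof}

\section{Real-analytic submanifolds}\label{S:analytic}

Here we prove Theorem~\ref{T:analytic}. A bounded domain with real-analytic
boundary has finite type \cite{DF,DA}, so the preceding results apply, and
$\partial\Omega$ contains no nonconstant holomorphic disk.

We need three facts, for which we refer to \cite{BM}.
\begin{itemize}
\item[(a)] A semianalytic germ is contained in a real-analytic germ of the same dimension.
\item[(b)] (\L ojasiewicz) If $g,h$ are continuous subanalytic functions on a compact
subanalytic set, and $h$ vanishes wherever $g$ does, then $|g|\ge c|h|^N$ for some
$c>0$ and $N\ge1$. Distances to bounded semianalytic sets are subanalytic.
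\item[(c)] (Hironaka) Let $W$ be a semianalytic subset of a real-analytic manifold $X$
of dimension $l$, and let $x\in X$. There are finitely many real-analytic maps
$\pi_i:\RR^l\to X$ and compact sets $K_i$ such that $\bigcup_i\pi_i(K_i)$ is a
neighborhood of $x$, and each $\pi_i^{-1}(W)$ is a union of quadrants.
A {\em quadrant} is defined by requiring each coordinate to be positive, negative or zero.
\end{itemize}

Suppose that $M$ is totally real and complex-tangential. Near a given point of $M$,
choose holomorphic coordinates in which that point is $0$ and $M\subset\RR^n$.
This changes distances only by bounded factors. Let $Y\subset M$ be a real-analytic
germ at $0$ of dimension $k\ge0$, and let $X$ be its complexification.
In a small neighborhood of $0$, the set $X$ is the zero set of a holomorphic map $f$,
it has complex dimension $k$, and $X\cap\RR^n=Y$. Define semianalytic sets
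$$
Z:=\overline{(X\cap\overline\Omega)\setminus Y},\qquad\Sigma:=Y\cap Z.
$$

\begin{lem}\label{L:dimension}
We have $\dim\Sigma<k$. In particular, $\Sigma$ is empty if $k=0$.
\end{lem}

\begin{proof}
The case $k=0$ is clear. Suppose that $\dim\Sigma=k\ge1$. The real points of a
complex-analytic set of dimension less than $k$ form a set of real dimension less than $k$.
So $\Sigma$ contains a $k$-dimensional real-analytic manifold near which $X$ is a
$k$-dimensional complex manifold. Complexifying a parametrization, we may locally identify
$X$ with $\CC^k$, and both $Y$ and $\Sigma$ with $\RR^k$. The closure of
$W:=\{z\in X\setminus\RR^k:\rho(z)\le0\}$ then contains an open subset of $\RR^k$.

By (c), some open subset of $\RR^k$ is covered by finitely many sets $\pi(\overline Q)$,
where $\pi$ is real-analytic and $Q$ is a quadrant with $\pi(Q)\subset W$.
Each set $\overline Q\cap\pi^{-1}(\RR^k)$ is a countable union of manifolds.
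By Sard's theorem, one of the maps $\pi$ has rank $k$ somewhere on one of these manifolds.
Hence there is a smooth map $a$, from a neighborhood of some $x_0\in\RR^k$ into
$\overline Q$, with $\pi(a(x))=x$. Fix $e\in Q$, and put $\Psi(x,s):=\pi(a(x)+se)$.
Then $\Psi(x,0)=x$, and $\Psi(x,s)\in W$ for $s>0$, because $\overline Q+se\subset Q$.

We now attach a disk by Bishop's method \cite{Bi}. Let $\sigma\ge0$ be a smooth
function on $\TT$ that vanishes on an arc $J$, but not identically.
Let $\mathcal C$ denote harmonic conjugation, and consider the equation
$$
\Re\Psi(x,t\sigma)+\mathcal C\bigl(\Im\Psi(x,t\sigma)\bigr)=x_0
$$
for $x$ in the H\"older space $C^{1,1/2}(\TT,\RR^k)$. When $t=0$, the left-hand side is
just $x$. By the implicit function theorem, there is a solution for small $t>0$,
and it tends to $x_0$ as $t\to0$. Then $\Psi(x,t\sigma)$ is the boundary value of a
holomorphic map $\phi:\DD\to X$, which tends to $x_0$ in $C^1(\overline\DD)$.
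It is real on $J$ but not on all of $\TT$, so it is nonconstant.

The function $h:=\rho\circ\phi$ satisfies $h\le0$ on $\TT$ and $h=0$ on $J$.
By \eqref{E:Levi}, for small $t$ we have $\Delta h\ge-|\nabla h|-|h|$ in $\DD$.
In other words, $\Delta h+B_1\cdot\nabla h+B_0h\ge0$ with $|B_0|,|B_1|\le1$.
This operator has the positive supersolution $2-|\zeta|^2$, so the maximum principle
and Hopf's lemma apply to it. Thus either $h\equiv0$, or $\nabla h\ne0$ on $J$.
The first alternative puts $\phi(\DD)$ inside $\partial\Omega$, which is impossible.
So is the second, since $M$ is complex-tangential, and therefore $d\rho$ annihilates
$T_xX=T_xY+iT_xY$ at the points $x\in\phi(J)$.
\end{proof}

\begin{lem}\label{L:induction}
For each such germ $Y$, there are a neighborhood $U$ of $0$ and a psh function $v$
on $\Omega\cap U$ such that $C\log\delta-C\le v\le\log\dist(\cdot,Y)+C$.
\end{lem}

\begin{proof}
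We use induction on $k$, and write $d_Y,d_Z,d_\Sigma$ for the distances to $Y,Z,\Sigma$.
Observe that $|f|\le Cd_Y$ and $d_Y\ge c\delta$, and that the zero set of $f$
in $\overline\Omega$ is $Y\cup Z$. If $0\notin Z$, then (b) gives $|f|\ge cd_Y^N$ on
$\overline\Omega$ near $0$, and we take $v:=\log|f|$. This covers the case $k=0$.

Otherwise $0\in\Sigma$. By Lemma~\ref{L:dimension} and (a), the germ $\Sigma$ lies in a
real-analytic germ $Y_1\subset Y$ of dimension less than $k$. Let $v_1$ be the
function supplied for $Y_1$ by the induction hypothesis. Then $v_1\le\log d_\Sigma+C$.
By (b), there are $c_2>0$ and $N\ge1$ such that, on $\overline\Omega$ near $0$,
$$
|f|\ge c_2d_Y^N\ \text{ where }d_Z\ge d_Y,\qquad
d_Y\ge c_2d_\Sigma^N\ \text{ where }d_Z\le d_Y.
$$
For a large constant $C'$, the function $v_2:=N^2v_1-C'$ therefore satisfies
$v_2\le\log(c_2d_Y^N)-1$ where $d_Z\le d_Y$. In particular $v_2<\log|f|$ near each
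point of $\Omega$ at which $d_Z=d_Y$. It follows that
$$
v:=
\begin{cases}
\max\{\log|f|,v_2\}, &d_Z<d_Y,\\
\log|f|, &d_Z\ge d_Y,
\end{cases}
$$
is psh. Both $\log|f|$ and $v_2$ obey the required upper bound where they are used.
The lower bound holds because $v\ge v_2$ in the first region,
and $v\ge\log(c_2d_Y^N)$ in the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:analytic}]
If $M$ is totally real and complex-tangential, then Lemma~\ref{L:induction} with $Y=M$
shows that each point of $M$ has a compact neighborhood in $M$ that possesses a barrier.
By Theorem~\ref{T:extension}, these neighborhoods satisfy \eqref{E:disk}.
Hence so does every compact subset of $M$, and Theorem~\ref{T:main} applies.

Conversely, suppose that all compact subsets of $M$ are interpolation sets.
Then $M$ is totally real by Theorem~\ref{T:main}. If it is not complex-tangential,
then it contains a real-analytic arc $\gamma$ with $d\rho(i\gamma'(0))\ne0$.
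The holomorphic extension of $\gamma$ maps a half-disk centered at $0$ into $\Omega$.
So, for small $t>0$, any function in $A^\infty(\Omega)$ that vanishes on $\gamma([-t,0])$
also vanishes on $\gamma([0,t])$. Then $\gamma([-t,t])$ is not an interpolation set.
\end{proof}

\section{A rough curve in the sphere}\label{S:curve}

We now construct the curve of Theorem~\ref{T:curve}. In this section $\theta$ denotes
a variable. We use the holomorphic coordinates $(\theta,x)\in(\CC/2\pi\ZZ)\times\CC$
given by
$$
z(\theta,x):=2^{-1/2}e^{i\theta}(e^{ix},e^{-ix}),
\qquad|\Re x|<1,\quad s:=|\Im\theta|+|\Im x|<1.
$$
The real points form a totally real surface in $\partial\BB$.
Since $|z|^2=e^{-2\Im\theta}\cosh(2\Im x)$, there is a constant $c_3>0$ such that
the points of $\BB$ in this chart satisfy $\delta\le2\Im\theta$ and lie in the region
$\Gamma:=\{\Im\theta\ge c_3s^2\}$.

Let $N_1:=4$ and $N_{k+1}:=N_k^{20}$. For real $\theta$, put
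$$
g_k(\theta):=\sum_{j=1}^kN_j^{-3/5}\cos N_j\theta,\qquad g:=\lim_{k\to\infty}g_k.
$$
Then $|g|<1/2$, and the lacunary series $g$ is H\"older-continuous with exponent $3/5$.
Our curve is $E:=\{z(\theta,g(\theta)):\theta\in\RR\}$.

\begin{lem}\label{L:curvebarrier}
The curve $E$ has a barrier.
\end{lem}

\begin{proof}
Fix a real $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. Let $k\ge2$,
and write $N:=N_k$. The constants below do not depend on $k$. For real $\theta,x$, set
$$
a:=\chi\bigl(N^{2/5}(x-g_{k-1}(\theta))\bigr),\qquad
b:=2N^{3/5}(x-g_{k-1}(\theta))\,a.
$$
The $j$th derivative of $g_{k-1}$ is $O(N^{j/20})$. Hence the derivatives of $a$ and $b$
of order $j$ are $O(N^{1/5+9j/20})$. Extend $a$ to complex arguments by the Taylor sum
$$
a(\xi+iy):=\sum_{|\alpha|\le J}\partial^\alpha a(\xi)\frac{(iy)^\alpha}{\alpha!}
\qquad(\xi,y\in\RR^2),\qquad J:=1000,
$$
and extend $b$ in the same way. In $\dbar a$ and $\dbar b$, all terms cancel
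except those of degree $J$ in $y$. Define
$$
P_k:=1-be^{iN\theta}+ae^{2iN\theta},\qquad v_k:=\tfrac12\log\bigl(|P_k|^2+N^{-40}\bigr).
$$
At the real points $(\theta,g_k(\theta))$ we have $a=1$ and $b=2\cos N\theta$,
and therefore $P_k=0$.

On $\Gamma$ we have $s^j|e^{iN\theta}|\le C_jN^{-j/2}e^{-N\Im\theta/2}$.
Since $9/20<1/2$, it follows that, on $\Gamma$,
\begin{equation}\label{E:P}
\begin{gathered}
|P_k-1|\le CN^{1/5}e^{-N\Im\theta/2},\qquad|\nabla P_k|\le CN^2,\\
|\dbar P_k|+|\nabla\dbar P_k|\le CN^{2-J/20}=CN^{-48}.
\end{gathered}
\end{equation}
The function $\zeta\mapsto\frac12\log(|\zeta|^2+N^{-40})$ is subharmonic, and its first and
second derivatives are $O(N^{20})$ and $O(N^{40})$. By the chain rule,
$$
\cH v_k\ge-CN^{40}|\nabla P_k||\dbar P_k|-CN^{20}|\nabla\dbar P_k|\ge-C/N_k.
$$

Put $D:=s+|\Re x-g(\Re\theta)|$. As $g$ is H\"older-continuous, $D\le Cd^{3/5}$ near $E$.
We have $|P_k-1|\le C/N$ if $\Im\theta\ge N^{-9/10}$, and $P_k=1$ if
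$|\Re x-g_{k-1}(\Re\theta)|\ge2N^{-2/5}$. At the remaining points of $\BB$,
we have $s\le CN^{-9/20}$. So there is an index $k_0$ such that, for $k\ge k_0$,
\begin{equation}\label{E:negligible}
|v_k|\le C/N_k\quad\text{unless both}\quad
\delta\le2N_k^{-9/10}\ \text{ and }\ D\le3N_k^{-2/5}.
\end{equation}
Thus $v:=\sum_{k\ge k_0}v_k$ converges locally uniformly on the part of $\BB$ in the chart,
and $v+C|z|^2$ is psh there. Since $v_k\ge-20\log N_k$, and $\log N_k$ grows geometrically,
\eqref{E:negligible} also gives $v\ge C\log\delta-C$.

For the upper bound, join $(\theta,x)$ to $(\Re\theta,\Re x)$ and then to
$(\Re\theta,g_k(\Re\theta))$ by segments. These lie in $\Gamma$, so \eqref{E:P} gives
\begin{equation}\label{E:vk}
v_k\le2\log N_k+\log\bigl(D+N_{k+1}^{-3/5}\bigr)+C.
\end{equation}
Given a point of $\BB$ close to $E$, let $k>k_0$ be the index with
$3N_{k+1}^{-2/5}<D\le3N_k^{-2/5}$. By \eqref{E:negligible}, $\sum_{j>k}v_j\le C$.
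For $k_0\le j<k$, we have $D\le3N_{j+1}^{-2/5}$, so \eqref{E:vk} gives
$v_j\le-\frac3{10}\log N_{j+1}+C$. Only finitely many of these bounds are positive,
and consequently
$$
\sum_{k_0\le j<k}v_j\le-\tfrac3{10}\log N_k+C.
$$
Finally, $v_k\le\frac15\log N_k+C$ by \eqref{E:P}, and $v_k\le2\log N_k+\log D+C$
by \eqref{E:vk}. Averaging these with weights $19/20$ and $1/20$, we get
$$
v_k\le\tfrac{29}{100}\log N_k+\tfrac1{20}\log D+C.
$$
Altogether $v\le\frac1{20}\log D+C\le\frac3{100}\log d+C$.
Hence $\frac{100}3(v+C|z|^2)$ is a barrier.
\end{proof}

\begin{lem}\label{L:notzero}
No function in $A(\BB)$ has zero set $E$.
\end{lem}

\begin{proof}
Suppose that $f\in A(\BB)$ vanishes exactly on $E$, and that $|f|<1$.
For $\Im\theta>0$ and real $x$, put $h(\theta,x):=-\log|f(z(\theta,x))|$, and let
$$
H(t):=\int_0^{2\pi}h(\theta+it,g(\theta))\,d\theta\qquad(t>0).
$$
Then $H(t)\to\infty$ as $t\to0$.

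At the point $z=z(\theta+it,x)$, with $\theta,x$ real, the vector $\partial z/\partial x$
is complex-orthogonal to $z$. The ball contains the complex disk in this direction with
center $z$ and radius $(1-e^{-2t})^{1/2}$, and $-\log|f|$ is positive and harmonic on it.
So Harnack's inequality gives $|\partial_x\log h(\theta+it,x)|\le Ct^{-1/2}$ for $t<1$.
If $|\sigma|\le t^{9/10}$, then $|g(\theta+\sigma)-g(\theta)|\le Ct^{27/50}$, and therefore
$$
h(\theta+\sigma+it,g(\theta))\ge(1-Ct^{1/25})\,h(\theta+\sigma+it,g(\theta+\sigma)).
$$
On the other hand, $h$ is harmonic in its first variable, and bounded where the
imaginary part of that variable is at least $t$. Hence
$$
h(\theta+2it,g(\theta))
=\frac1\pi\int_\RR\frac t{\sigma^2+t^2}\,h(\theta+\sigma+it,g(\theta))\,d\sigma.
$$
Discard the range $|\sigma|>t^{9/10}$, which has Poisson mass $O(t^{1/10})$,
insert the preceding inequality, and integrate in $\theta$. We obtain
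$H(2t)\ge(1-Ct^{1/25})H(t)$ for small $t$. It follows that $H(2^{-j})$ stays
bounded as $j\to\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:curve}]
The curve $E$ is totally real, and it satisfies \eqref{E:disk} by
Lemma~\ref{L:curvebarrier} and Theorem~\ref{T:extension}. By Theorem~\ref{T:main}
it is an interpolation set. By Lemma~\ref{L:notzero} it is not a zero set for $A(\BB)$.
The last assertion follows, because a compact set $K\subset\partial\BB$ is a zero set
for $A(\BB)$ if and only if $A(\BB)|_K=C(K)$ \cite[Theorem~10.1.2]{Ru}.
\end{proof}

\section{Zero sets and earlier interpolation theorems}\label{S:history}

In the disk, the basic tool for these problems is an outer function whose modulus
is governed by the distance to $E$. Such functions go back to Carleson \cite{Car},
and Taylor and Williams \cite{TW}, among others, made them flat on $E$.
Theorems~\ref{T:extension} and \ref{T:amplify} are psh counterparts of these two
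constructions. The device of interpolating the reciprocal of a linear function,
used in Lemma~\ref{L:necessity}, is also classical in one variable.

For strictly pseudoconvex domains, the earlier results are of three kinds.
Hakim and Sibony \cite{HS} and Chaumat and Chollet \cite{CC1} established peak and
interpolation properties of compact subsets of complex-tangential manifolds.
Bruna and Ortega \cite{BO} carried the one-variable theory over to subsets of
smooth transverse curves in the sphere. Chaumat and Chollet \cite{CC2} gave
a sufficient condition for interpolation of infinite order, modeled on \eqref{E:ATW},
in terms of coverings of $E$ by non-isotropic balls. The usual method in this subject
starts from a holomorphic function that vanishes exactly on $E$, and in Gudayol's
work on Hardy--Sobolev spaces \cite{Gu} the existence of such a function is a hypothesis.
Theorem~\ref{T:curve} shows that no method of this kind can reach all the
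interpolation sets for $A^\infty$, even in the ball. Our criterion, unlike a covering
condition, depends on the complex structure through analytic disks,
and we do not give a purely metric form of it.

For weakly pseudoconvex domains, the closest results are those of Noell
\cite{No1,No2} on complex-tangential curves in boundaries of finite type.
Theorem~\ref{T:analytic} allows manifolds of any dimension, with no assumption of
convexity or of constant type, although it requires real-analyticity. It should be
distinguished from the theorem of Burns and Stout \cite{BS}, which concerns strictly
pseudoconvex domains and interpolation by functions holomorphic across the boundary.

Finally, several of the devices in \S\S\ref{S:extension}--\ref{S:proof} have a history.
Bounded functions with large Hessian were used to build psh peak functions by
Sibony \cite{Si}, and to push a boundary of finite type outwards by Cho \cite{Ch}.
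The idea of obtaining boundary regularity from H\"ormander's estimate on thin
pseudoconvex neighborhoods appears in the work of H\"ormander and Wermer \cite{HW}
and of Dufresnoy \cite{Du}.

\end{document}
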